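\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathcal C}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\myparagraph}[1]{\medskip\noindent{\bf #1.}}

\begin{document}
\title{Delayed descent: The distortion of finite metrics\\ in a fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the exponent in Bourgain's embedding theorem in every fixed dimension: each $n$-point metric space embeds into $\R^d$ with distortion $n^{1/\lceil d/2\rceil+o(1)}$. This matches a topological lower bound of [Matou\v{s}ek, 1990] and settles the case of odd $d\ge3$, where the best upper bound had been $n^{2/d+o(1)}$. In particular, the worst-case distortion in $\R^3$ is $n^{1/2+o(1)}$. The bound is new even for subsets of Euclidean space, where no linear map can attain it.

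The proof uses a decomposition technique that we call {\em delayed descent}. Every point passes through the scales on a clock of its own, which stops whenever the point is cut by a majority of several partitions. The clocks define a deformed metric that behaves like a complex of dimension $(d-1)/2$, and a quantitative general position argument then applies.
\end{abstract}

\section{Introduction}

Bourgain's theorem~\cite{Bourgain85} embeds every $n$-point metric space into Euclidean space with distortion $O(\log n)$, and this order is optimal~\cite{LLR95}. The dimension of the target has to grow with $n$. If the dimension is fixed in advance, as it is when one wants to draw the metric in the plane or in space, then the distortion becomes a power of $n$. The first question is which power.

Matou\v{s}ek~\cite{Mat90} studied this question in 1990. By projecting Bourgain's embedding onto a random subspace, he obtained distortion $O(n^{2/d}(\log n)^{3/2})$ in $\R^d$. By discretizing a simplicial complex that does not embed topologically, he proved the lower bound $\Omega(n^{1/\lceil d/2\rceil})$. The exponents agree when $d$ is even, and the answer for $d=1$ is $\Theta(n)$. For every odd $d\ge3$ a polynomial gap remained; in $\R^3$ the bounds were $n^{1/2}$ and roughly $n^{2/3}$ (see the survey~\cite{IM04}). To our knowledge, neither exponent has been improved since.

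We show that the topological bound is the correct one. Thus the worst-case exponent is dictated entirely by the failure of $q$-dimensional complexes to embed into $\R^{2q}$. Our starting point is the measured descent of Krauthgamer, Lee, Mendel and Naor~\cite{KLMN}, in which different parts of a space are decomposed at different speeds. There the speed is read off from the volume of balls. Here it is determined by the partitions themselves, and it is used to lower the topological dimension of the space.

\myparagraph{Related work} Later work on low-dimensional targets includes trade-offs between dimension and distortion~\cite{ABN11}, better exponents for trees~\cite{Gupta00,BMMV03}, and hardness of approximating the optimal distortion~\cite{MS10}.

Several of our ingredients have known antecedents. Covers by $2q-1$ disjoint families, with each point covered $q$ times, go back to Kolmogorov and Ostrand~\cite{Ostrand65}. Nested partitions that pad two points at once are used for planar metrics in~\cite[Section~3]{KLMN}. Letting large sets absorb small sets of the same color is standard in the theory of Nagata dimension~\cite{LS05}. The loss of $n^{1/q}$ for padding every point in one of $q$ hierarchies appears in Ramsey partitions and tree covers~\cite{MN07,BFN22}, and is akin to inequalities between volume and Urysohn width~\cite{Guth17}. Finally, our embedding first spreads the space at random and then removes the few remaining collisions. This follows the thick embeddings of bounded-degree complexes by Gromov and Guth~\cite{GG12}, which generalize those of Kolmogorov and Barzdin~\cite{KB67}. Those results concern a given complex at a single scale. We must produce the complex, and handle all scales in the same $d$ coordinates.

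\subsection{Notation}\label{sec:notation}

The distortion of an injective map $f$ is the product of the Lipschitz constants of $f$ and $f^{-1}$. Let $D_d(n)$ be the infimum of those $D$ such that every $n$-point metric space embeds into $\ell_2^d$ with distortion at most $D$. Since all dimensions are fixed, we may work with the $\ell_\infty$ norm, which is denoted $\|\cdot\|$ throughout. Diameters refer to this norm unless another metric is indicated. The {\em grid of side $r$} is the partition of $\R^m$ into the cubes $r(z+[0,1)^m)$, $z\in\mathbb Z^m$. We write $N_r(Y)$ for the number of these cubes that meet $Y$.

Except in Theorem~\ref{thm:main} and Section~\ref{sec:lower}, we assume that
$$d=2q-1,\qquad q\ge2,$$
and we call the elements of $\{1,\ldots,d\}$ {\em colors}. Note that any two sets of $q$ colors intersect. A term $o(1)$ tends to zero as $n\to\infty$, uniformly in the space being embedded, with all other parameters fixed.

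\myparagraph{Majority covers} The following structure takes the place of the decomposition bundles of~\cite{KLMN}.

\begin{definition}[Bundle of majority covers]\label{def:bundle}
Let $X\subseteq\ell_\infty^m$ have $n$ points, and let $H\ge1$. An $H$-bundle on $X$ consists of a metric $\rho$ on $X$ with $\rho(x,y)\le\|x-y\|$ and, for every $w\ge1$, families $\C_1(w),\ldots,\C_d(w)$ of nonempty subsets of $X$, called cores, with the following properties.
\begin{enumerate}
\item Every $x\in X$ lies in a core of $\C_i(w)$ for at least $q$ colors $i$.
\item Every core of $\C_i(w)$ has $\rho$-diameter at most $Hw$, and distinct cores of $\C_i(w)$ are at $\rho$-distance at least $w$.
\item For $r\ge w$, let $W$ be the union of all cores in $\C_1(w),\ldots,\C_d(w)$ whose diameter in the norm $\|\cdot\|$ exceeds $r$. Then $N_r(W)\le Hn(w/r)^q$.
\end{enumerate}
\end{definition}

The first two properties say that $(X,\rho)$ looks $(q-1)$-dimensional at every scale. The third limits both the amount by which $\rho$ contracts distances and the number of places where it does so.

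\subsection{Results}

\begin{theorem}[Optimal exponent in every dimension]\label{thm:main}
For every fixed integer $d\ge1$,
$$D_d(n)=n^{1/\lceil d/2\rceil+o(1)}.$$
\end{theorem}

The new part is the upper bound for odd $d\ge3$. It lowers the exponent from $2/3$ to $1/2$ in $\R^3$, from $2/5$ to $1/3$ in $\R^5$, and so on. In particular, passing from dimension $2q-1$ to dimension $2q$ never changes the exponent. If $0<\theta<1$ and $1/\theta$ is not an integer, then for all large $n$ the least dimension that accommodates every $n$-point metric with distortion $n^\theta$ is exactly $2\lceil1/\theta\rceil-1$.

\myparagraph{Dimension reduction} The Johnson--Lindenstrauss lemma~\cite{JL84} and Matou\v{s}ek's upper bound both reduce dimension by a linear map. The next observation, proved in Section~\ref{sec:lower}, shows that this cannot give Theorem~\ref{thm:main}. In every odd dimension $d\ge3$, nonlinear reduction of Euclidean point sets therefore beats linear reduction by a power of $n$ in the worst case.

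\begin{proposition}\label{prop:linear}
For fixed $d$ and large $n$, there is a set of at most $n$ points in $\R^{d+1}$ on which every linear map into $\R^d$ has distortion $\Omega(n^{2/d})$.
\end{proposition}

\subsection{The main technical lemmas}

The proof has two parts, which interact only through Definition~\ref{def:bundle}. They are carried out in Sections~\ref{sec:descent} and~\ref{sec:embedding}.

\begin{lemma}[Decomposition lemma]\label{lem:decomp}
Fix $q\ge2$ and $m$. Every $n$-point set $X\subseteq\ell_\infty^m$ whose nonzero distances are at least $1$ admits an $H$-bundle with $H=n^{o(1)}$.
\end{lemma}

\begin{lemma}[Main embedding lemma]\label{lem:main}
Fix $q\ge2$, $m$, and a function $H=n^{o(1)}$. Let $X\subseteq\ell_\infty^m$ be an $n$-point set whose nonzero distances are at least $n$. If $X$ admits an $H$-bundle, then $X$ embeds into $\ell_\infty^{2q-1}$ with distortion at most $n^{1/q+o(1)}$.
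\end{lemma}

We also use the following bounds of Matou\v{s}ek~\cite{Mat90}:
\begin{equation}\label{eq:mat}
D_1(n)=O(n),\qquad D_m(n)=O\bigl(n^{2/m}(\log n)^{3/2}\bigr)\quad\text{for fixed }m\ge3.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound is due to Matou\v{s}ek; we recall its proof in Section~\ref{sec:lower}. For $d\le2$ the upper bound is in \eqref{eq:mat}. Otherwise let $q=\lceil d/2\rceil\ge2$, and fix $m\ge3$. By \eqref{eq:mat}, any $n$-point metric space embeds into $\ell_\infty^m$ with distortion $n^{2/m+o(1)}$. Rescale the image so that its nonzero distances are at least $n$, and apply Lemmas~\ref{lem:decomp} and~\ref{lem:main}. Since $2q-1\le d$, this gives $D_d(n)\le n^{1/q+2/m+o(1)}$. The constant $m$ is arbitrary, so the theorem follows.
\end{proof}

\section{Delayed descent}\label{sec:descent}

In this section we prove Lemma~\ref{lem:decomp}. At every scale we take $d$ randomly shifted grids, and consecutive scales differ by a large constant $b$. A point lies close to the boundaries of $q$ of these grids with probability about $b^{-q}$. When this happens, it waits for the next scale. Among $n$ points, the longest wait should span a ratio of scales of about $n^{1/q}$, which explains the exponent. Delays are forgiven at a slow rate $\gamma$, so that they do not accumulate when there are very many scales.

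Fix $\gamma\in(0,1)$, and an integer $b\ge8$ so large that
\begin{equation}\label{eq:b}
2^d(10m)^q\,b^{-\gamma}\le\tfrac14 .
\end{equation}
In particular $b^\gamma\ge4$. Implicit constants in this section depend only on $q,m,\gamma$.

\subsection{The clocks}

For every color $i$ and integer $s\ge1$ we will choose a translate $P_{i,s}$ of the grid of side $b^s$. A point $x$ is {\em $(i,s)$-padded} if the closed ball of radius $5b^{s-1}$ about $x$ lies in one cube of $P_{i,s}$. The scale $s$ is {\em good} for $x$ if $x$ is $(i,s)$-padded for at least $q$ colors $i$, and {\em bad} otherwise. Define the {\em delay} of $x$ by $e_0(x)=0$ and
$$
e_s(x)=\begin{cases}e_{s-1}(x)+1&\text{if $s$ is bad for $x$,}\\ \max\{e_{s-1}(x)-\gamma,0\}&\text{if $s$ is good for $x$.}\end{cases}
$$
The {\em clock} of $x$ is $\tau_s(x)=s-e_s(x)$. It stays put at a bad scale, and advances by an amount in $[1,1+\gamma]$ at a good scale.

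\begin{claim}\label{claim:potential}
The translates can be chosen so that for every $s\ge0$,
$$\Phi_s:=\sum_{x\in X}b^{(q-\gamma)e_s(x)}\le2n.$$
\end{claim}

\begin{proof}
We have $\Phi_0=n$. Given the translates at scales below $s$, choose $P_{1,s},\ldots,P_{d,s}$ uniformly and independently. A point fails to be $(i,s)$-padded with probability at most $10m/b$. A bad scale requires at least $q$ failures, so it has probability at most $2^d(10m/b)^q$. By \eqref{eq:b} and $q-\gamma\ge1$,
$$
\E\,\Phi_s\le\Bigl(2^d(10m/b)^qb^{q-\gamma}+b^{-\gamma(q-\gamma)}\Bigr)\Phi_{s-1}+n\le\tfrac12\Phi_{s-1}+n\le2n.
$$
Fix an outcome for which $\Phi_s\le2n$.
\end{proof}

Fix such translates. In particular, $e_s(x)\le\log_b(2n)$ for all $s$ and $x$. Set
$$E=1+\log_b(2n),\qquad H_0=2b\,(2bn)^\gamma.$$

A {\em link of scale} $a$, where $a\ge0$ is an integer, is a pair $y,z\in X$ with $\|y-z\|\le b^a$. Its {\em cost} is $b^{\max\{\tau_a(y),\tau_a(z)\}}$. Let $\rho_0(x,y)$ be the least total cost of a chain of links from $x$ to $y$. All costs are at least $1$, so $\rho_0$ is a metric. Since $\tau_a\le a$ and nonzero distances are at least $1$,
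\begin{equation}\label{eq:rho}
\rho_0(x,y)\le b\|x-y\|.
\end{equation}

\subsection{The cores}

Fix an integer $u\ge1$. The {\em local scale} of $x$ is
$$\ell(x)=\min\{s:\ \tau_s(x)\ge u\}.$$
The clock of $x$ advances at $\ell(x)$, so this scale is good for $x$. The bound on the delays gives
\begin{equation}\label{eq:ell}
u\le\ell(x)<u+E,\qquad u\le\tau_{\ell(x)}(x)<u+2.
\end{equation}
We first show that a cheap chain is short as long as it avoids points of large local scale.

\begin{claim}\label{claim:chain}
Suppose that a chain of links has total cost at most $b^u/H_0$, and that $\ell\le s$ at all of its points, except possibly the last. Then its endpoints are at distance at most $b^{s-1}$ in $\|\cdot\|$.
\end{claim}

\begin{proof}
After removing loops, the chain has fewer than $n$ links. Consider a link of scale $a$ that starts at $y$. Its cost is less than $b^u$, so $\tau_a(y)<u$, and hence $a<\ell(y)\le s$. Therefore
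$$\tau_a(y)\ge u-(1+\gamma)(\ell(y)-a)\ge u-(1+\gamma)(s-a).$$
It follows that $b^a$ is at most $b^{s-u}b^{\gamma(s-a)}$ times the cost of the link. The links with $b^{s-a}\le2bn$ thus have total length at most $b^s(2bn)^\gamma/H_0=b^{s-1}/2$. Each of the other links has length less than $b^{s-1}/(2n)$.
\end{proof}

Put $\delta=b^u/(EH_0)$. For each $x\in X$, choose a point $p(x)\in X$ that maximizes $\ell(y)-\rho_0(x,y)/\delta$ over $y\in X$, and write $\sigma(x)=\ell(p(x))$. Comparing with $y=x$ and using \eqref{eq:ell}, we get
\begin{equation}\label{eq:leader}
\rho_0(x,p(x))\le E\delta=b^u/H_0.
\end{equation}
Local scales are integers, so maximality also implies that $\ell(y)\le\sigma(x)$ whenever $\rho_0(x,y)<\rho_0(x,p(x))+\delta$. Applying Claim~\ref{claim:chain} to cheapest chains from $x$ gives
\begin{equation}\label{eq:near}
\|x-p(x)\|\le b^{\sigma(x)-1},\qquad\text{and}\qquad\|x-y\|\le b^{\sigma(x)-1}\ \text{ whenever }\rho_0(x,y)<\delta.
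\end{equation}

Call $x$ an {\em $i$-seed} if $p(x)$ is $(i,\sigma(x))$-padded. Since $\sigma(x)$ is good for $p(x)$, every point is an $i$-seed for at least $q$ colors $i$. Call two $i$-seeds {\em adjacent} if their $\rho_0$-distance is less than $\delta$. The {\em cores of color $i$} are the connected components of the resulting graph. Distinct cores of the same color are at $\rho_0$-distance at least $\delta$.

\begin{claim}\label{claim:diam}
Let $C$ be a connected set of $i$-seeds on which $\sigma\le s$. Then $\diam(C)\le2b^s$, and the $\rho_0$-diameter of $C$ is at most $R_s:=2(2^{s-u+1}-1)b^{u+2}$.
\end{claim}

\begin{proof}
We use induction on $s\ge u-1$. For $s=u-1$ the set is empty. Let $s\ge u$ and $C'=\{x\in C:\sigma(x)=s\}$. If $C'$ is empty, we are done by induction. Otherwise each component of $C\setminus C'$ is adjacent to $C'$, and has diameter at most $2b^{s-1}$ and $\rho_0$-diameter at most $R_{s-1}$.

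Suppose that $x,x'\in C'$ are adjacent to each other, or to the same component of $C\setminus C'$. By \eqref{eq:near}, which may be applied from either end of an edge, $\|x-x'\|\le2b^{s-1}+2b^{s-2}\le3b^{s-1}$. Hence $\|p(x)-p(x')\|\le5b^{s-1}$. As $p(x)$ is $(i,s)$-padded, $p(x)$ and $p(x')$ lie in the same cube of $P_{i,s}$. Since $C$ is connected, all of $p(C')$ lies in one cube.

Every point of $C$ is within distance $4b^{s-1}$ of $p(C')$, so $\diam(C)\le b^s+8b^{s-1}\le2b^s$. Any two points of $p(C')$ form a link of scale $s$, whose cost is less than $b^{u+2}$ by \eqref{eq:ell}. By \eqref{eq:leader}, every point of $C$ is within $\rho_0$-distance $R_{s-1}+\delta+E\delta\le R_{s-1}+b^u$ of $p(C')$. The $\rho_0$-diameter of $C$ is therefore at most $2R_{s-1}+2b^{u+2}=R_s$.
\end{proof}

\begin{claim}\label{claim:large}
Let $s\ge u$ and $Z_s=\{z\in X:\ell(z)>s\}$. Then $|Z_s|\le2nb^{-(q-\gamma)(s-u)}$. Every point that lies in a core of diameter greater than $2b^s$ is within distance $3b^s$ of $Z_s$.
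\end{claim}

\begin{proof}
If $z\in Z_s$, then $\tau_s(z)<u$, so $e_s(z)>s-u$. The bound on $|Z_s|$ follows from Claim~\ref{claim:potential}.

Let $x$ lie in a core of diameter greater than $2b^s$. By Claim~\ref{claim:diam}, the core contains a point with $\sigma>s$. Follow a path in the core from $x$ towards that point, and stop at the first $x'$ with $\sigma(x')>s$. By Claim~\ref{claim:diam} and \eqref{eq:near}, $\|x-x'\|\le2b^s+b^{s-1}$. Now follow a cheapest chain from $x'$ to $p(x')\in Z_s$, and stop at its first point $z\in Z_s$. By \eqref{eq:leader} and Claim~\ref{claim:chain}, $\|x'-z\|\le b^{s-1}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomp}]
Let $\rho=\rho_0/b$, so that $\rho(x,y)\le\|x-y\|$ by \eqref{eq:rho}. Given $w\ge1$, let $u$ be the least integer for which $b^u/(EH_0)\ge bw$. Then $u\ge1$ and $b^u=O(n^{2\gamma}w)$. Let $\C_i(w)$ be the family of cores of color $i$ constructed for this $u$.

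We have already verified property~(1) and the separation in property~(2). Since $2^E\le(2bn)^\gamma$, Claim~\ref{claim:diam} and \eqref{eq:ell} bound the $\rho$-diameter of every core by $O(n^{3\gamma}w)$.

For property~(3), let $s$ be the largest integer with $2b^s\le r$. If $s<u$, then $N_r(W)\le n\le n(2b^u/r)^q$. If $s\ge u+E$, then $Z_s$ is empty, and so is $W$. In the remaining case $b^{\gamma(s-u)}\le(2bn)^\gamma$, and Claim~\ref{claim:large} gives
$$N_r(W)\le4^m|Z_s|=O\bigl(n^{\gamma}\cdot n\,(b^u/r)^q\bigr).$$
Thus we have an $H$-bundle with $H=O(n^{(2q+1)\gamma})$. As $\gamma>0$ is arbitrary, the lemma follows.
\end{proof}

\section{Proof of the main embedding lemma}\label{sec:embedding}

We construct the embedding from coarse to fine, one digit at a time. At most levels the digits are random. Each point then has $q$ coordinates with independent digits, and this thins out the preimage of a small cube at the rate of a $q$-dimensional packing. At the remaining levels we use the fact that any two points have a color in common to remove the surviving collisions.

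Fix constants $\kappa\in(1,q)$ and $\eta>0$, and an integer $P\ge4q+8$. At the end we will take $\kappa$ close to $q$, then $P$ large, and then $\eta$ small. We assume throughout that $n$ is large. Put
$$K=\lceil n^\eta\rceil,\qquad w_j=K^j,\qquad c=2q+2.$$
Any quantity of the form $n^{o(1)}$ is thus smaller than any fixed positive power of $K$. For $j\ge0$, the members of $\C_1(w_j),\ldots,\C_d(w_j)$ are the {\em cores of level $j$}. Choose a representative $x_C\in C$ for every core $C$.

\subsection{Interpolating between cores}

\begin{lemma}\label{lem:interp}
There is $\Lambda=n^{o(1)}$ with the following property. Let $j\ge0$, let $i$ be a color, and assign a value in $[0,w_j]$ to each core of $\C_i(w_j)$. Then some function $g:X\to[0,w_j]$ takes these values on these cores, and satisfies:
\begin{enumerate}
\item[(a)] $g$ is $\Lambda$-Lipschitz with respect to $\rho$;
\item[(b)] $g(x)=g(y)$ whenever $\rho(x,y)\le w_j/n^2$;
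\item[(c)] $g$ is constant on every core of $\C_i(w_l)$, for all $0\le l<j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By {\em collapsing} a family of sets we mean passing to the largest pseudometric that is at most the current one and gives each of the sets diameter zero. Let $J=\lceil3/\eta\rceil$ and $l_0=\max\{0,j-J\}$. Start with $\rho^{(l_0-1)}=\rho$. For $l=l_0,\ldots,j-1$, obtain $\rho^{(l)}$ from $\rho^{(l-1)}$ by collapsing $\C_i(w_l)$. We claim that
\begin{equation}\label{eq:collapse}
\rho\le\Lambda_l\,\rho^{(l)}+2Hw_l,\qquad\text{where }\Lambda_l=(4H)^{l-l_0+1}.
\end{equation}
This is trivial for $l=l_0-1$. Suppose that it holds for $l-1$. Since $K\ge4H$, any pair with $\rho\ge w_l$ satisfies $\rho\le2\Lambda_{l-1}\rho^{(l-1)}$.

The distance $\rho^{(l)}(x,y)$ is realized by a chain that visits $t\ge0$ distinct cores of $\C_i(w_l)$, and consists of $t+1$ segments measured in $\rho^{(l-1)}$. If $t=0$, then \eqref{eq:collapse} is immediate. Otherwise, each of the $t-1$ inner segments has $\rho$-length at least $w_l$. Its $\rho$-length, together with the $\rho$-diameter of the core that precedes it, is therefore at most $2(1+H)\Lambda_{l-1}\le\Lambda_l$ times its $\rho^{(l-1)}$-length. The last core and the two outer segments contribute an additive error of at most $Hw_l+4Hw_{l-1}\le2Hw_l$. This proves \eqref{eq:collapse}.

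Consequently, distinct cores of $\C_i(w_j)$ are at $\rho^{(j-1)}$-distance at least $w_j/(2(4H)^J)$. Obtain $\rho^*$ from $\rho^{(j-1)}$ by collapsing all pairs with $\rho\le w_j/n^2$. This also collapses every core of level $l<l_0$, because $Hw_l\le Hw_j/n^3$. A simple chain uses fewer than $n$ such pairs, so this last step decreases distances by at most $w_j/n$. Distinct cores of $\C_i(w_j)$ are therefore at $\rho^*$-distance at least $w_j/\Lambda$, where $\Lambda=4(4H)^J=n^{o(1)}$.

The prescribed values now define a $\Lambda$-Lipschitz function, with respect to $\rho^*$, on the union of these cores. Extend it to $X$ by McShane's formula, and truncate it to $[0,w_j]$.
\end{proof}

Choose an integer $j_*$ with $w_{j_*}\ge\diam(X)$. For $j=j_*,j_*-1,\ldots,0$, in this order, we will construct a map $g_j:X\to[0,w_j]^d$. Its $i$th coordinate will be either zero or a function supplied by Lemma~\ref{lem:interp} for the level $j$ and the color $i$. Write
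$$F_j=\sum_{j<l\le j_*}g_l,\qquad f=F_{-1}.$$
The map $f$ will be our embedding. Three facts hold regardless of the values that we prescribe.

First, let $x\ne y$ and $t=\rho(x,y)$. The levels with $w_l\le t$ contribute at most $2t$ to $\|F_j(x)-F_j(y)\|$. The levels with $w_l\ge n^2t$ contribute nothing. There are at most $2/\eta+1$ other levels, and each contributes at most $\Lambda t$. So every $F_j$ is $n^{o(1)}$-Lipschitz with respect to $\rho$. In particular,
\begin{equation}\label{eq:upper}
\|f(x)-f(y)\|\le n^{o(1)}\|x-y\|.
\end{equation}

Second, by the same Lipschitz bound and property~(2), there is $\Gamma=n^{o(1)}$ such that
\begin{equation}\label{eq:osc}
\diam(F_j(C))\le\Gamma w_j\qquad\text{for every core $C$ of level $j$}.
\end{equation}

Third, the $i$th coordinate of $F_j$ is constant on each $C\in\C_i(w_j)$, by Lemma~\ref{lem:interp}(c). By choosing the value of $g_j$ there, {\em we may prescribe the $i$th coordinate of $F_{j-1}$ on $C$ modulo $w_j$}, separately for each $i$ and $C$.

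\subsection{Spreading}

Call an integer $j$ {\em separating} if $j\equiv0\pmod P$, {\em idle} if $j\equiv-1,\ldots,-(c+1)\pmod P$, and {\em spreading} otherwise. At idle levels we set $g_j=0$. The spreading levels have density $\theta=1-(c+2)/P\ge1/2$. Let $A$ be the least positive multiple of $P$ with $K^{\kappa\theta A}\ge n$. Then $A$ is bounded independently of $n$, and
\begin{equation}\label{eq:A}
K^A\le K^Pn^{1/(\kappa\theta)}.
\end{equation}

Let $\nu(j,a)$ be the number of spreading levels $l$ with $j<l<a$, and set
$$T(j,a)=\max\bigl\{K^c,\ nK^{-\kappa\nu(j,a)}\bigr\}.$$
An {\em $a$-cube} is a cube of the grid of side $w_a$ in $\R^m$. A {\em box} is a closed axis-parallel cube in $\R^d$. We maintain the following invariant.
\begin{quote}
$(I_j)$\quad For every box $B$ of side $2w_j$ and every integer $a\ge0$, the set $F_j^{-1}(B)$ meets at most $T(j,a)$ of the $a$-cubes.
\end{quote}

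The invariant holds for $j=j_*$. Indeed, $T(j_*,a)\ge n$ when $a\le j_*$, and $X$ meets at most $2^m$ of the $a$-cubes when $a>j_*$. Next, if $B'$ is a box of side at most $3w_{j-1}$, then for any choice of $g_j$,
\begin{equation}\label{eq:contain}
F_{j-1}^{-1}(B')\subseteq F_j^{-1}(B),\qquad\text{where }B=B'-[0,w_j]^d\text{ has side at most }2w_j.
\end{equation}
Thus $(I_j)$ implies $(I_{j-1})$ whenever $j$ is not a spreading level.

At level $j$, the cubes of the grid of side $w_j$ in $\R^d$ are called {\em tiles}.

\begin{lemma}\label{lem:spread}
If $j$ is a spreading level and $(I_j)$ holds, then $g_j$ can be chosen so that $(I_{j-1})$ holds.
\end{lemma}

\begin{proof}
For $a\le j$ there is nothing to prove, since $T(j-1,a)\ge n$. If $T(j,a)=K^c$, then the required bound follows from \eqref{eq:contain}. Call the remaining values of $a$ {\em active}. They satisfy $j<a\le j+A$.

\myparagraph{The random digits} The grids of sides $w_0,w_1,\ldots$ in $\R^m$ are nested. We can therefore order $X$ so that the points of every $a$-cube are consecutive, for all $a\ge0$. Fix a tile $S$. For each active $a$, list the $a$-cubes that meet $F_j^{-1}(S)$, and cut the order on $F_j^{-1}(S)$ after every $\lfloor T(j,a)/K^{c-1}\rfloor$ of them. By $(I_j)$, this makes at most $2AK^{c-1}$ cuts in total. The resulting intervals are the {\em groups} of $S$. For every active $a$:
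\begin{itemize}
\item each group meets at most $T(j,a)/K^{c-1}$ of the $a$-cubes;
\item at most $2AK^{c-1}$ of the $a$-cubes meet more than one group of $S$.
\end{itemize}
The groups of all the tiles partition $X$. For every color $i$ and group $U$, choose $\xi_{i,U}\in\{0,\ldots,K-1\}$ uniformly and independently. If $C\in\C_i(w_j)$ and $x_C\in U$, prescribe the $i$th coordinate of $F_{j-1}$ on $C$ to be $\xi_{i,U}w_{j-1}$ modulo $w_j$.

\myparagraph{Counting cubes} Fix an active $a$ and a box $B'$ of side $3w_{j-1}$ with vertices in $w_{j-1}\mathbb Z^d$. Let $B$ be as in \eqref{eq:contain}. Write $T=T(j,a)$ and $T'=T(j-1,a)$. Then
$$T'\ge K^c,\qquad T'\ge K^{-\kappa}T,\qquad T'\ge nK^{-\kappa(a-j)}.$$
Let $\mathcal Q$ be the set of $a$-cubes that meet $F_j^{-1}(B)$, so that $|\mathcal Q|\le T$. We bound the number of those that meet $F_{j-1}^{-1}(B')$ by dividing them into three classes.

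Call $Q\in\mathcal Q$ {\em late} if it meets a core of level $j$ with diameter greater than $w_a$. By property~(3), the number of late cubes is at most
$$HnK^{-q(a-j)}\le T'/4.$$

Let $\mathcal S$ be the set of tiles that contain a point within distance $\Gamma w_j$ of $B$, and let $M=3^m|\mathcal S|=n^{o(1)}$. The {\em neighbors} of $Q$ are the $3^m$ $a$-cubes whose closures meet the closure of $Q$. Call $Q\in\mathcal Q$ {\em split} if one of its neighbors meets two groups of the same tile in $\mathcal S$. The number of split cubes is at most
$$2AMK^{c-1}\le T'/4.$$

If $Q\in\mathcal Q$ is not split, let $\mathcal U(Q)$ be the set of groups of tiles in $\mathcal S$ that meet a neighbor of $Q$. Then $|\mathcal U(Q)|\le M$. Call such a cube $Q$ {\em hit} if the following holds for at least $q$ colors $i$: for some $U\in\mathcal U(Q)$, the number $\xi_{i,U}w_{j-1}$ is congruent modulo $w_j$ to a point of the $i$th side of $B'$.

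Suppose that $Q$ is neither late nor split, and contains a point $x$ with $F_{j-1}(x)\in B'$. For at least $q$ colors $i$, the point $x$ lies in some $C\in\C_i(w_j)$. For each such $C$, the representative $x_C$ lies in a neighbor of $Q$, since $\diam(C)\le w_a$. Also, $F_j(x_C)$ lies in a tile of $\mathcal S$, by \eqref{eq:osc}. So the group of $x_C$ belongs to $\mathcal U(Q)$, and it follows that $Q$ is hit.

\myparagraph{Concentration} It remains to bound the number $Z$ of hit cubes. Each side of $B'$ contains four multiples of $w_{j-1}$, and different colors are independent. Hence
$$\E Z\le2^d(4M/K)^q\,T\le K^{-\kappa}T/4.$$
Let $c_U$ be the number of cubes $Q\in\mathcal Q$ that are not split and have $U\in\mathcal U(Q)$. Changing $\xi_{i,U}$ changes $Z$ by at most $c_U$. We have $c_U\le3^mT/K^{c-1}$ and $\sum_Uc_U\le MT$. The bounded differences inequality~\cite{McD89} states that $\Pr[Z\ge\E Z+t]\le\exp(-2t^2/\sum_{i,U}c_U^2)$. Since $c-1=2q+1$, it gives
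$$
\Pr\bigl[Z>T'/2\bigr]\le\exp\left(-\frac{2(K^{-\kappa}T/4)^2}{d\,3^mMT^2/K^{2q+1}}\right)\le\exp\left(-\frac{K}{8d\,3^mM}\right)=\exp\bigl(-n^{\eta-o(1)}\bigr).
$$
There are at most $A$ active values of $a$, and at most $n(K+4)^d$ boxes $B'$ for which $F_j^{-1}(B)$ is nonempty. So some choice of the digits gives $Z\le T'/2$ in all cases. Then every $F_{j-1}^{-1}(B')$ meets at most $T'$ of the $a$-cubes. Every box of side $2w_{j-1}$ lies in one of the boxes $B'$, so $(I_{j-1})$ holds.
\end{proof}

\subsection{Separating}

\begin{lemma}\label{lem:separate}
Suppose that $j$ is a separating level and $(I_j)$ holds. Then $g_j$ can be chosen so that, whatever choices are made at the later levels, all $x,y\in X$ satisfy
$$\|x-y\|>3w_{j+A}\quad\Longrightarrow\quad\|f(x)-f(y)\|\ge w_{j-c-1}/2.$$
\end{lemma}

\begin{proof}
We have $\nu(j,j+A)=\theta A$, so $T(j,j+A)=K^c$. Moreover, $HnK^{-qA}\le Hn^{1-q/(\kappa\theta)}<1$. By property~(3), every core of level $j$ therefore has diameter at most $w_{j+A}$.

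The {\em label} of a core $C$ of level $j$ is the pair consisting of the tile that contains $F_j(x_C)$ and the $(j+A)$-cube that contains $x_C$. By $(I_j)$, each tile occurs in at most $K^c$ labels. Say that two distinct labels {\em conflict} if their tiles are at distance at most $(2\Gamma+3)w_j$. Each label conflicts with at most $n^{o(1)}K^c<K^{c+1}$ others. We can thus greedily give each label a number in $\{0,\ldots,K^{c+1}-1\}$, so that conflicting labels receive different numbers. If the label of $C\in\C_i(w_j)$ has number $h$, prescribe the $i$th coordinate of $F_{j-1}$ on $C$ to be $hw_{j-c-1}$ modulo $w_j$.

Now let $\|x-y\|>3w_{j+A}$. The map $f-F_j$ takes values in $[0,2w_j]^d$. So if $\|F_j(x)-F_j(y)\|>3w_j$, then $\|f(x)-f(y)\|>w_j$, and we are done.

Otherwise, use property~(1) and $d=2q-1$ to find one color $i$, and cores $C,C'\in\C_i(w_j)$, with $x\in C$ and $y\in C'$. We have $\|x_C-x_{C'}\|>w_{j+A}$, so the labels of $C$ and $C'$ are distinct. By \eqref{eq:osc}, they conflict. Hence the $i$th coordinates of $F_{j-1}(x)$ and $F_{j-1}(y)$ differ by at least $w_{j-c-1}$. The next $c+1$ levels are idle, so $f-F_{j-1}$ takes values in $[0,2w_{j-c-2}]^d$. Therefore
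\[
\|f(x)-f(y)\|\ge w_{j-c-1}-2w_{j-c-2}\ge w_{j-c-1}/2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Choose the constants so that $1/(\kappa\theta)+\eta P<1$. By \eqref{eq:A}, we then have $3w_A<n$. Construct $g_{j_*},\ldots,g_0$, using Lemma~\ref{lem:spread} at the spreading levels and Lemma~\ref{lem:separate} at the separating levels.

Given distinct $x,y\in X$, let $j$ be the largest multiple of $P$ with $3w_{j+A}<\|x-y\|$. Since $\|x-y\|\ge n$, we have $0\le j\le j_*$. Also $\|x-y\|\le3w_{j+A+P}$, so Lemma~\ref{lem:separate} gives
$$\|f(x)-f(y)\|\ge\frac{\|x-y\|}{6K^{A+P+c+1}}.$$
Together with \eqref{eq:upper} and \eqref{eq:A}, this bounds the distortion of $f$ by
$$n^{1/(\kappa\theta)+\eta(2P+c+1)+o(1)}.$$
By taking $\kappa$ close to $q$, then $P$ large, and then $\eta$ small, we can make the exponent arbitrarily close to $1/q$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

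In this section $d\ge1$ is arbitrary. For completeness, we first recall Matou\v{s}ek's argument.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:main}]
Let $q=\lceil d/2\rceil$, and let $S\subseteq\ell_\infty^{2q+3}$ be the $q$-skeleton of the standard $(2q+2)$-simplex. By the van Kampen--Flores theorem~\cite[Section~5.1]{Mat03}, every continuous map $S\to\R^{2q}$ identifies two points that lie in disjoint faces. Two such points are at distance at least $1/(q+1)$.

Let $X$ be the set of points of $S$ whose coordinates are multiples of $1/N$. Then $|X|=O(N^q)$, and every point of $S$ is within distance $1/N$ of $X$. A $1$-Lipschitz map $f:X\to\ell_\infty^{2q}$ extends, coordinate by coordinate, to a $1$-Lipschitz map on $S$. Hence there are $x,y\in X$ with $\|x-y\|\ge1/(q+1)-2/N$ and $\|f(x)-f(y)\|\le2/N$. Since $d\le2q$, it follows that $D_d(n)=\Omega(n^{1/q})$.
\end{proof}

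\begin{proof}[Proof of Proposition~\ref{prop:linear}]
Let $V=\{t/N:t=-N,\ldots,N\}$ and $V'=\{-t/N^2:t=0,\ldots,N-1\}$. Every number in $[-1,1]$ is within $N^{-2}$ of $V-V'$. For each $l\le d+1$, put into $X\subseteq\R^{d+1}$ all points whose $l$th coordinate is $1$ and whose other coordinates lie in $V$. Also put in all points whose $l$th coordinate is $0$ and whose other coordinates lie in $V'$. Then $|X|=O(N^d)$.

Let $L:\R^{d+1}\to\R^d$ be linear and $1$-Lipschitz on $X$. Since $X$ contains the origin and the standard basis vectors, $\|Lz\|\le(d+1)\|z\|$ for all $z$. The kernel of $L$ contains a vector $v$ with $v_l=\|v\|=1$ for some $l$. There are $x,y\in X$ with $x_l-y_l=1$ and $\|x-y-v\|\le N^{-2}$. For this pair, $\|x-y\|\ge1$ and $\|Lx-Ly\|\le(d+1)N^{-2}$. Taking $N$ of order $n^{1/d}$ completes the proof.
\end{proof}

\begin{remark}
Our argument determines the exponent of $D_d(n)$, but not its exact order. We do not know whether, for odd $d\ge3$, the factor $n^{o(1)}$ in Theorem~\ref{thm:main} can be replaced by a power of $\log n$, or by a constant.
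\end{remark}

\begin{thebibliography}{99}

\bibitem{ABN11} I.~Abraham, Y.~Bartal, and O.~Neiman. Advances in metric embedding theory. {\em Adv. Math.}, 228:3026--3126, 2011.

\bibitem{BMMV03} R.~Babilon, J.~Matou\v{s}ek, J.~Maxov\'a, and P.~Valtr. Low-distortion embeddings of trees. {\em J. Graph Algorithms Appl.}, 7:399--409, 2003.

\bibitem{BFN22} Y.~Bartal, O.~N. Fandina, and O.~Neiman. Covering metric spaces by few trees. {\em J. Comput. System Sci.}, 130:26--42, 2022.

\bibitem{Bourgain85} J.~Bourgain. On Lipschitz embedding of finite metric spaces in Hilbert space. {\em Israel J. Math.}, 52:46--52, 1985.

\bibitem{GG12} M.~Gromov and L.~Guth. Generalizations of the Kolmogorov--Barzdin embedding estimates. {\em Duke Math. J.}, 161:2549--2603, 2012.

\bibitem{Gupta00} A.~Gupta. Embedding tree metrics into low-dimensional Euclidean spaces. {\em Discrete Comput. Geom.}, 24:105--116, 2000.

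\bibitem{Guth17} L.~Guth. Volumes of balls in Riemannian manifolds and Uryson width. {\em J. Topol. Anal.}, 9:195--219, 2017.

\bibitem{IM04} P.~Indyk and J.~Matou\v{s}ek. Low-distortion embeddings of finite metric spaces. In {\em Handbook of Discrete and Computational Geometry}, 2nd edition. CRC Press, 2004.

\bibitem{JL84} W.~B. Johnson and J.~Lindenstrauss. Extensions of Lipschitz mappings into a Hilbert space. {\em Contemp. Math.}, 26:189--206, 1984.

\bibitem{KB67} A.~N. Kolmogorov and Ya.~M. Barzdin. On the realization of networks in three-dimensional space. {\em Problemy Kibernet.}, 19:261--268, 1967.

\bibitem{KLMN} R.~Krauthgamer, J.~R. Lee, M.~Mendel, and A.~Naor. Measured descent: A new embedding method for finite metrics. {\em Geom. Funct. Anal.}, 15:839--858, 2005.

\bibitem{LS05} U.~Lang and T.~Schlichenmaier. Nagata dimension, quasisymmetric embeddings, and Lipschitz extensions. {\em Int. Math. Res. Not.}, (58):3625--3655, 2005.

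\bibitem{LLR95} N.~Linial, E.~London, and Y.~Rabinovich. The geometry of graphs and some of its algorithmic applications. {\em Combinatorica}, 15:215--245, 1995.

\bibitem{Mat90} J.~Matou\v{s}ek. Bi-Lipschitz embeddings into low-dimensional Euclidean spaces. {\em Comment. Math. Univ. Carolin.}, 31:589--600, 1990.

\bibitem{Mat03} J.~Matou\v{s}ek. {\em Using the Borsuk--Ulam Theorem}. Springer, 2003.

\bibitem{MS10} J.~Matou\v{s}ek and A.~Sidiropoulos. Inapproximability for metric embeddings into $\R^d$. {\em Trans. Amer. Math. Soc.}, 362:6341--6365, 2010.

\bibitem{McD89} C.~McDiarmid. On the method of bounded differences. In {\em Surveys in Combinatorics}, pages 148--188. Cambridge Univ. Press, 1989.

\bibitem{MN07} M.~Mendel and A.~Naor. Ramsey partitions and proximity data structures. {\em J. Eur. Math. Soc.}, 9:253--275, 2007.

\bibitem{Ostrand65} P.~A. Ostrand. Dimension of metric spaces and Hilbert's problem 13. {\em Bull. Amer. Math. Soc.}, 71:619--622, 1965.

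\end{thebibliography}
\end{document}
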